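\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\TI{\mathcal I}
\def\dd{\mathsf d}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\lra{\leftrightarrow}
\def\Inf{\operatorname{Inf}}
\def\Cov{\operatorname{Cov}}
\def\diam{\operatorname{diam}}
\def\Two{\mathrm{Two}}
\def\Det{\mathrm{Det}}

\begin{document}

\title{Sharpness on both sides of the percolation transition\\ for monotone finitary models on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Van den Berg proved that the percolation transition is sharp for planar spin systems that are monotone finitary functions of i.i.d.\ variables, have the symmetries of the square lattice, and have a coding tail $O(m^{-2-\gamma})$. We prove sharpness on both sides of the critical point in every dimension $d\ge2$, with no symmetry other than translation invariance. The whole supercritical phase has local uniqueness, percolation in slabs, and finite clusters with an exponential tail for the diameter and a surface-order tail for the volume. A coding tail $O(m^{-d-\gamma})$ suffices, and so does $o(m^{-d})$ if the coding commutes with translations. Thus every monotone finitary factor of finite expected coding volume is covered. The exponent $d$ is optimal. The proof uses neither a Markov property nor finite energy.
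\end{abstract}

\section{Introduction}

Kesten's work \cite{Ke} on the square lattice shows that, at every non-critical parameter, either the open clusters or the closed dual clusters have an exponential tail. Russo \cite{Ru} isolated the principle behind it, an approximate zero-one law, and Higuchi \cite{Hi} extended the result to the $+$ spins of the planar Ising model. Van den Berg \cite{vdB} then found one theorem that contains both cases. It applies to planar spin systems with a monotone, finitary representation by i.i.d.\ variables. Its proof uses duality, lattice symmetries and an RSW theorem.

In higher dimensions the statement splits into two problems. Subcritical sharpness is due to Menshikov \cite{Me} and Aizenman and Barsky \cite{AB} for Bernoulli percolation. Duminil-Copin, Raoufi and Tassion \cite{DRT} found a robust proof based on the OSSS inequality \cite{OSSS}; see also \cite{Hu,HM}.

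Supercritical sharpness is harder to extend. For Bernoulli percolation it is the theorem of Grimmett and Marstrand \cite{GM}, and there are recent proofs on other transitive graphs \cite{CMT,DERST}. These proofs explore a cluster and use that the rest of the configuration is still fresh. Among dependent models it is known for the FK-Ising model \cite{Bo}, the Boolean model \cite{DT}, certain Gaussian fields \cite{DGRS,Se} and Voronoi percolation \cite{DS}. The last three works are the closest to ours. They compare the model with a finite-range truncation by local surgery, which needs the truncation error to be small compared with the cost of the surgery. Under van den Berg's hypothesis the error in a box of side $m$ is only $m^{-\gamma}$, with $\gamma$ arbitrarily small, and there need be no finite energy.

In this paper we prove both halves for van den Berg's class in every dimension, without lattice symmetries, and we determine the critical tail exponent. The subcritical half is an adaptation of \cite{DRT,Hu}. The main contribution is the supercritical half, which rests on three ingredients.

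\smallskip\noindent
(a) An approximate zero-one law for unions of translates of an event, in the spirit of \cite{FK}. It gives a polynomial uniqueness zone, as in \cite{AKN,Ce}. The chaining of translates used there is modelled on \cite{EH}.

\noindent
(b) The OSSS inequality applied to the cluster itself, as a set-valued function. It shows that clusters cannot be thin. This replaces the Grimmett--Marstrand exploration.

\noindent
(c) The bound on important separators from the theory of graph algorithms \cite{CLL,MR}. It replaces finite energy when we remove the sprinkling.

\smallskip
Section 2 states the results, Section 3 collects the tools, and Section 4 proves the main theorem. Section 5 shows that the exponent cannot be lowered.

\section{Statement of the main theorem and some corollaries}

\subsection{Terminology and set-up}

Let $d\ge2$, let $\|\cdot\|$ be the maximum norm, $B_r=\{v\in\Z^d:\|v\|\le r\}$, and $\partial B_r$ the outermost layer of $B_r$. Let $\mu^{(h)}$, for $h$ in an open interval $\HH$, be probability measures on $\{0,\dots,k\}$. We assume that each $q_l(h)=\mu^{(h)}(\{l,\dots,k\})$, $1\le l\le k$, is continuously differentiable and strictly increasing. Under $P_h$ the variables $X_j$, indexed by a countable set $I$, are i.i.d.\ with law $\mu^{(h)}$. The spins $\si_v$, $v\in\Z^d$, satisfy the following.

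\begin{itemize}
\item[(i)] Each $\si_v$ is a measurable increasing function of $X$ with values $\pm1$.
\item[(ii)] There are sets $I_v(1)\subset I_v(2)\subset\dots\subset I$ with $\sup_v|I_v(m)|<\infty$ for each $m$. The \emph{coding radius} $R_v$, the least $m$ such that the values $(X_j)_{j\in I_v(m)}$ determine $\si_v$, is a.s.\ finite.
\item[(iii)] For some $\alpha>0$, $I_v(m)\cap I_w(m)=\emptyset$ whenever $m<\alpha\|v-w\|$.
\item[(iv)] For each $h$ the law of $\si$ is translation invariant.
\end{itemize}

The representation is \emph{equivariant} if $\Z^d$ acts on $I$ so that translation by $x$ carries $\si_v$ and $I_v(m)$ to $\si_{v+x}$ and $I_{v+x}(m)$. We consider two tail conditions. Neither requires uniformity in $h$.
\begin{itemize}
\item[(A)] For each $h$ there is $\gamma>0$ with $\sup_vP_h(R_v>m)=O(m^{-d-\gamma})$.
\item[(B)] The representation is equivariant, and $P_h(R_0>m)=o(m^{-d})$ for each $h$.
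\end{itemize}

A site is \emph{open} if its spin is $+1$. Paths use nearest-neighbour steps, and $*$-paths use steps of norm $1$. We write $\lra$ for connection by an open path, $\C$ for the open cluster of $0$, and $\C^{-*}$ for its closed $*$-cluster. Put $\theta(h)=P_h(|\C|=\infty)$ and $h_c=\inf\{h:\theta(h)>0\}$.

The \emph{local uniqueness} event $U_M$ requires two things: $[0,M)^d$ contains an open path of diameter at least $M/4$, and any two open paths of diameter at least $M/4$ in $B_{3M}$ are connected in $B_{5M}$.

\subsection{Statement of the main theorem and some special cases}

\begin{thm}\label{main}
Assume (i)--(iv), and either (A) or (B).

\noindent(a) For each $h>h_c$ there is $c>0$ such that:
\begin{itemize}
\item[(a1)] $P_h(U_M)\to1$ as $M\to\infty$, and for all $n\ge1$,
\[P_h(n\le\diam\C<\infty)\le e^{-cn},\qquad P_h(n\le|\C|<\infty)\le e^{-cn^{(d-1)/d}}.\]
\item[(a2)] $P_h(B_n\not\lra\infty)\le e^{-cn^{d-1}}$, and some slab $\Z^2\times[-M,M]^{d-2}$ percolates. If $d=2$, then $|\C^{-*}|$ has an exponential tail.
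\end{itemize}
(b) For each $h<h_c$, $|\C|$ has an exponential tail. If $d=2$, then $P_h(|\C^{-*}|=\infty)>0$.
\end{thm}

\begin{thm}\label{opt}
(a) For an equivariant representation with $E_hR_0^s<\infty$ for all $s<d$ and all $h$, statements (a2) and (b) of Theorem \ref{main} hold.

\noindent(b) For each $s<d$ there is an equivariant representation with $\sup_hP_h(R_0>m)=O(m^{-s})$ for which, on a whole interval of parameters, both $P_h(|\C|\ge n)$ and $P_h(B_n\not\lra\infty)$ are at least a fixed negative power of $n$ for infinitely many $n$.
\end{thm}

\noindent{\bf Special cases.}
The theorem of \cite{vdB} is the case $d=2$, $|I_v(m)|\le m$ of (A), with a uniform tail bound and with rotation and reflection invariance. Its conclusion is contained in (a2) and (b), so these symmetries are unnecessary even in the plane. Condition (B) holds for every monotone finitary factor with $E_hR_0^d<\infty$ for all $h$.

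The space-time construction of the Ising model in \cite[Section 2]{vdB} does not use planarity. Its inputs are weak spatial mixing for $\beta<\beta_c$ \cite{ABF,Hi} and the theorem of \cite{MO}, and it gives an exponential coding tail. So Theorem \ref{main} applies to the $+$ spins on $\Z^d$, with the external field as parameter.

\medskip\noindent{\bf Remarks.}
We say nothing about $h=h_c$, and we do not prove (a1) under the weaker hypothesis of Theorem \ref{opt}(a). The example in Theorem \ref{opt}(b) has $|I_v(m)|>m$, so the optimality refers to the coding radius and not to the number of variables read.

\section{Preliminaries}

Constants $c,C$ may depend on the model and on fixed parameters, but not on the scale. We write $\C_D(x)$ for the open cluster of $x$ inside $D$, and $\C_r(x)=\C_{x+B_r}(x)$.

\subsection{Mixing and positive association}

Give each index $j$ a \emph{location} $\pi(j)$, namely a site $v$ that minimizes $\min\{m:j\in I_v(m)\}$. Indices in no $I_v(m)$ can be ignored. By (iii), after replacing $I_v(m)$ by $I_v(\lfloor\alpha m\rfloor)$, all of $I_v(m)$ is located in $v+B_m$.

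Consequently an event defined by the spins in $D$, intersected with $\{R_v\le m\ \forall v\in D\}$, depends only on variables located in $D+B_m$. In particular $\si$ is mixing, hence ergodic. By (i) and Harris' inequality, increasing events are positively correlated.

Call a compact interval $J$ \emph{regular} if on $J$ all $q_l'\ge c_0>0$ and $\sup_vP_h(R_v>m)\le C_0m^{-d-\gamma}$, with fixed $c_0,C_0,\gamma$. Under (A) every interval contains a regular one. For the tail bound this is Baire's theorem, since $P_h(R_v>m)$ is continuous in $h$. In the rest of this subsection and the next, $h$ lies in a regular interval $J$.

To \emph{evaluate} $v$ is to read $I_v(1),I_v(2),\dots$ until $\si_v$ is determined. We say that $v$ \emph{needs} $j$ if $j$ is read. This has probability at most $p(v,j):=P_h(R_v\ge\|v-\pi(j)\|)$. With $a=\gamma/(d+\gamma)$, the tail bound gives, for $L\ge1$ and $0<t\le1$,
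\begin{equation}\label{load}
\sum_{\|v-\pi(j)\|>L}p(v,j)\le CL^{-\gamma},\qquad \sum_v\min\{t,p(v,j)\}\le Ct^a .
\end{equation}

\subsection{Approximate zero-one laws}

Let $X^{j,l}$ be $X$ with $X_j$ set to $l$. For bounded increasing $f$ put
\[\nabla_jf=f(X^{j,k})-f(X^{j,0}),\qquad\Inf_j(f)=E_h\nabla_jf,\qquad\TI(f)=\sum_j\Inf_j(f).\]
We identify events with their indicators. Varying $h$ in finitely many coordinates only, we get Russo's inequality
\begin{equation}\label{russo}
\frac d{dh}E_hf\ge c_0\TI(f)\quad\text{for a.e. }h,\qquad\text{hence}\qquad
c_0\int_{h'}^{h''}\TI(f)\,dh\le E_{h''}f-E_{h'}f.
\end{equation}

The influence inequality of \cite{BKKKL,FK} (see \cite[Section 4.5]{Gr}) says that
$\TI(G)\ge cP(G)(1-P(G))\log\frac1{2\max_j\Inf_j(G)}$
for increasing events $G$ of finitely many variables. Together with \eqref{russo} it gives
\begin{equation}\label{bk}
\Big[\log\frac{P_h(G)}{1-P_h(G)}\Big]_{h'}^{h''}\ge c\int_{h'}^{h''}\log^+\frac1{2\sup_j\Inf_j(G)}\,dh .
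\end{equation}
This extends to increasing events of finitely many spins. Indeed, approximate $G$ by the event that the first $n$ variables force $G$. The influences converge uniformly in $j$, and Fatou's lemma applies.

An \emph{algorithm} reads variables one at a time, adaptively, and a.s.\ stops. Let $\delta_j$ be the probability that it reads $j$. For finite sets let $\dd(K,K')=|K\triangle K'|/|K\cup K'|$, with $\dd(\emptyset,\emptyset)=0$; this is the Jaccard metric. We use two forms of the OSSS inequality \cite{OSSS}. Suppose the algorithm computes a function $g$ with values in $[0,1]$, or an increasing finite-set-valued function $F$. Then, for increasing $f$ and an independent copy $F'$ of $F$,
\begin{align}
|\Cov(f,g)|&\le\sum_j\delta_j\Inf_j(f),\label{os1}\\
E\,\dd(F,F')&\le\sum_j\delta_j\,E\,\dd\big(F(X^{j,0}),F(X^{j,k})\big).\label{os2}
\end{align}
We recall the proof. Let $j_1,\dots,j_T$ be the indices read, and let $Z^t$ equal $X$ on $j_{t+1},\dots,j_T$ and an independent copy $X'$ elsewhere. Then $Z^T=X'$, and $Z^0$ has the law of $X$ and gives the same output as $X$. The configurations $Z^{t-1}$ and $Z^t$ differ only at $j_t$. Given the first $t-1$ answers, $Z^{t-1}$ has law $P_h$. Summing over $t$ gives both inequalities.

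Let $H(n)=\sum_{i\le n}1/i$. For $K\subset K'$ we have $\dd(K,K')\le H(|K'|)-H(|K|)$. So the last expectation in \eqref{os2} is at most $\Inf_j(H(|F|))$.

\begin{lem}\label{boost}
For each $\ep>0$ there is $\kappa>0$ such that the following holds for all large $m$. Let $G$ be an increasing event of finitely many spins, let $A\subset\Z^d$ with $|A|=m$, and let $[h,h+\ep]\subset J$. If $P_h(G)\ge m^{-\kappa}$, then $P_{h+\ep}\big(\bigcup_{x\in A}(G+x)\big)\ge1-m^{-\kappa}$.
\end{lem}

\begin{proof}
Let $Y=m^{-1}\sum_{x\in A}1_{G+x}$, and let $1_v$ indicate that $v$ is open. By (iv), \eqref{os1} and \eqref{load},
\[\Cov(Y,1_v)=m^{-1}\sum_{x\in A}\Cov(G,1_{v-x})\le C\TI(G)/m .\]
Harris' inequality given $X_j$ yields
\[\Cov(Y,1_v)\ge\Cov\big(E[Y|X_j],E[1_v|X_j]\big)\ge c\Inf_j(Y)\Inf_j(1_v).\]
Also $\Inf_j(Y)\le\sum_v\Inf_j(1_v)\le C(\sup_v\Inf_j(1_v))^a$ by \eqref{load}. Hence $\Inf_j(Y)\le C(\TI(G)/m)^e$ with $e=a/(1+a)$. By \eqref{russo}, $\sup_j\Inf_j(Y)\le Cm^{-e}$ outside a set of parameters of measure $\ep/4$.

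Put $s=m^{-e/2}$ and assume $\kappa\le e/4$. Among the positive multiples of $s$ below $m^{-\kappa}/2$ there is a $t$ with $\int_h^{h+\ep}P_u(t-s\le Y<t)\,du\le Cm^{-e/4}$. Now
\[\Inf_j(\{Y\ge t\})\le\Inf_j(Y)/s+CP(t-s\le Y<t).\]
So on a set of parameters of measure $\ep/2$ all these influences are at most $m^{-e/5}$. Since $P_h(Y\ge t)\ge m^{-\kappa}/2$, the claim follows from \eqref{bk} if $\kappa$ is small.
\end{proof}

\begin{lem}\label{dev}
Let $g=\sum_yg_y$ be a finite sum of increasing $[0,1]$-valued functions, computed by algorithms with $\sum_y\delta_j(y)\le\Lambda$ for all $j$ and all $h\in[h',h'']$. Then, for $t\ge2E_{h''}g$,
\[P_{h'}(g\ge t)\le e^{-c(h''-h')t/\Lambda},\qquad P_{h''}(g=0)\le e^{-c(h''-h')E_{h'}g/\Lambda}.\]
\end{lem}

\begin{proof}
By \eqref{os1}, $\Cov(f,g)\le\Lambda\TI(f)$. For $f=1_{g\ge t}$ the covariance is at least $tP(g\ge t)/2$. For $f=1_{g>0}$ it equals $P(g=0)Eg$. Apply \eqref{russo} and integrate.
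\end{proof}

The next lemma is Hutchcroft's ghost-field argument \cite{Hu}.

\begin{lem}\label{ghost}
Let $D$ be finite, $x\in D$, and $1/V+\max_{y\in D}E_{h''}\min\{1,|\C_D(y)|/V\}\le t\le1/4$. Then, for $h'<h''$,
\[P_{h'}(|\C_D(x)|\ge V)\le\exp(-c(h''-h')t^{-a}).\]
\end{lem}

\begin{proof}
Mark the sites of $D$ independently with probability $1/V$, and explore the clusters of the marked sites. This decides whether $\C_D(x)$ contains a mark. Each site is evaluated with probability at most $Ct$. So, averaged over the marks, $\delta_j\le Ct^a$ by \eqref{load}. Let $g=1-(1-1/V)^{|\C_D(x)|}$, and let $f$ indicate $|\C_D(x)|\ge V$. Then $\Cov(f,g)\ge(1-e^{-1}-t)Ef\ge Ef/3$. Apply \eqref{os1} for each set of marks, average, and use \eqref{russo}.
\end{proof}

\subsection{Finite-size criterion and lattice geometry}

The Peierls estimate applies to any field of good and bad sites with a fixed range of dependence and $P(\text{bad})\le\delta$. It says that a given site lies in a bad $*$-cluster of size at least $n$ with probability at most $(C\delta^c)^n$.

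\begin{lem}[as in \cite{vdB}]\label{fsc}
There is $\ep_d>0$ such that $|\C|$ has an exponential tail if, for some $M$,
\[P_h(B_M\lra\partial B_{3M})+|B_{3M}|\sup_vP_h(R_v>M)<\ep_d.\]
The same holds for closed $*$-paths and $\C^{-*}$.
\end{lem}

\begin{proof}
Call $x$ bad if $Mx+B_M\lra Mx+\partial B_{3M}$, or if $R_v>M$ for some $v\in Mx+B_{3M}$. This depends only on variables located in $Mx+B_{4M}$. If $\C$ is large, then $x$ is bad whenever $\C$ meets $Mx+B_M$. Apply the Peierls estimate.
\end{proof}

We use two facts on boundaries \cite{Ti}. First, let $A$ be finite and connected. Its \emph{outer boundary}, the set of its neighbours in the infinite component of $\Z^d\setminus A$, is $*$-connected. It has at least $\max\{\diam A,c|A|^{(d-1)/d}\}$ sites. Second, if $W$ is finite and $*$-connected, then its $*$-neighbours in the infinite component of $\Z^d\setminus W$ form a connected set.

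\begin{lem}\label{sep}
Let $G$ be a finite graph, $o$ a vertex and $T$ a set of vertices. For a vertex set $S\not\ni o$, let $T(S)$ be the set of vertices of $T$ connected to $o$ in $G-S$. The sets $S$ with $|S|+|T(S)|\le s$ give at most $8^s$ different sets $T(S)$.
\end{lem}

\begin{proof}
We use the theorem on important separators \cite{CLL}, \cite[Section 3.3]{MR}. For vertices $o,z$ of a finite graph, it gives a family of at most $4^s$ vertex sets $S^*$, each of size at most $s$ and separating $o$ from $z$, with the following property. For every separating set of size at most $s$, the component of $o$ after its removal is contained in the component of $o$ after removal of some $S^*$.

Add to $G$ a vertex $z$, and for each $v\in T$ a vertex $v'$ adjacent to $v$ and $z$. Then $S\cup\{v':v\in T(S)\}$ separates $o$ from $z$. The corresponding $S^*$ leaves each $v\in T(S)$ connected to $o$, so it contains $v'$. Thus $T(S)$ is encoded by a subset of $S^*$.
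\end{proof}

\section{Proof of Theorem \ref{main}}

Sections \ref{ssub}--\ref{slad} assume (A). Section \ref{sB} treats (B), and the last two subsections cover both cases.

\subsection{The subcritical phase}\label{ssub}

Let $h<h_c$, and take a regular $J\subset(h,h_c)$. Put $h_0=\max J$, fix a small $t_0$, and choose $V_0\ge1$ with $P_{h_0}(|\C|\ge V_0)\le t_0$. Define
\[t_{i+1}=t_i^{d+2},\qquad V_{i+1}=V_i/t_i,\qquad h_{i+1}=h_i-t_i^{a/2}.\]
All $h_i$ lie in $J$ if $t_0$ is small. Lemma \ref{ghost}, with $t=3t_i$ and $D\uparrow\Z^d$, shows inductively that $P_{h_i}(|\C|\ge V_i)\le t_i$. Since $V_i\le V_0t_i^{-1/(d+1)}$, we have $V_i^dt_i\to0$. So Lemma \ref{fsc} applies at the parameter $\min J$ with $M=\lceil V_i\rceil$, and monotonicity gives the exponential tail at $h$.

If $d=2$, then by the Borel--Cantelli lemma some box around $0$ is a.s.\ surrounded by no open circuit. Hence closed $*$-paths percolate. This proves (b) under (A).

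\subsection{A polynomial uniqueness zone}

Any interval above $h_c$ contains a regular interval $J=[h_-,h_+]$ on which $\theta\le\theta(h)<\frac43\theta$ for a constant $\theta>0$: work near a continuity point of $\theta(\cdot)$. Fix such a $J$ until the end of Section \ref{slad}. Let $\Two(w,N)$ be the event that two distinct open clusters of $B_N$ meet both $B_w$ and $\partial B_N$. It is increasing in $w$ and decreasing in $N$.

\begin{lem}\label{zone}
After a small increase of $h_-$, there is $\lambda\in(0,1)$ such that $\int_JP_h(\Two(N^\lambda,N))\,dh\le N^{-\lambda}$ for large $N$.
\end{lem}

\begin{proof}
Let $y,z\in B_n$ with $n\le N/8$. Let $G=\{y\lra z\text{ in }B_n\}$, and let $T$ be the event that $y$ and $z$ lie in distinct clusters of $B_N$ that both meet $\partial B_N$. We first show
\begin{equation}\label{twopt}
\int_JP_h(G)P_h(T)\,dh\le Cn^d/N .
\end{equation}
Let $f$ be the number of classes of sites of $\partial B_{N/2}$ under the relation `equal, or connected in $B_{N/2}$'. For $x\in B_{N/4}$ define $f_x$ in the same way after adding an edge between $x+y$ and $x+z$. Both functions are decreasing. The difference $f-f_x$ is nonnegative, equals $1$ on $T+x$, and vanishes on $G+x$. Hence, by Harris' inequality,
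\[P(T)P(G)\le-\Cov(f-f_x,G+x)\le\Cov(-f,G+x).\]
Compute $G+x$ by evaluating all of $x+B_n$. Summing \eqref{os1} over $x$ and using \eqref{load} gives $N^dP(T)P(G)\le Cn^d\TI(-f)$. Since $0\le f\le CN^{d-1}$, \eqref{russo} gives \eqref{twopt}.

Let $A=\{z:P_{h_-}(z\in\C_n(0))\ge n^{-d}\}$. For large $n$ it meets each $\partial B_i$ with $0\le i\le n$, so $0\in A$ and $|A|\ge n$. By Harris' inequality, two sites of $A+B_1$ are connected in $B_{n+1}$ with probability at least $cn^{-2d}$. Take $N=n^{5d+1}$, and let $T'$ be the event that $A+B_1$ meets two distinct clusters of $B_N$ that reach $\partial B_N$. By \eqref{twopt}, $\int_JP_h(T')\,dh\le C/n$.

By Lemma \ref{boost}, for $h\ge h_-+\ep$ some site of $A$ is connected to distance $3N$, except with probability $n^{-\kappa}$. We may take $\kappa\le1$. Put $w=n^{\kappa/(2d)}$. Suppose that, for every $x\in B_w$, the event $T'+x$ fails and $x+A$ contains such a site $y_x$. Then $y_x$ and $y_{x'}$ are connected in $B_{2N}$ for neighbours $x,x'$. Moreover any $x\in B_w$ that is connected to $\partial B_{2N}$ is connected in $B_{2N}$ to $y_x$. So $\Two(w,2N)$ fails. A union bound gives $\int_{h_-+\ep}^{h_+}P_h(\Two(w,2N))\,dh\le Cn^{-\kappa/2}$, and the lemma follows by monotonicity in $w$ and $N$.
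\end{proof}

In particular, each fixed subinterval of $J$ contains a parameter, depending on $N$, at which $\Two(N^\lambda,N)$ has probability $O(N^{-\lambda})$.

\subsection{A distant point that is easy to reach}

Trivially some site at distance $r$ is connected to $0$ inside $B_r$ with probability of order $r^{1-d}$. We improve this to $r^{-o(1)}$. The proof compares two facts: the set of sites that are easy to reach is as large as the cluster, and a substantial part of the cluster is far from the origin.

For $u\in(0,1)$ and large $n$ put
\[h_u=h_-+u(h_+-h_-),\quad r_u=\lceil n^{1+u}\rceil,\quad\tau_u(z)=P_{h_u}(z\in\C_{r_u}(0)),\quad\chi_u=\sum_z\tau_u(z).\]
Then $\theta n\le\chi_u\le Cn^{2d}$. By Helly's theorem we can restrict $n$ to a subsequence along which $\log\chi_u/\log n\to b(u)$ for all $u$, with $b$ nondecreasing. Continuity points in this subsection are those of $b$. A quantity is \emph{negligible} if it is smaller than every power of $1/n$.

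Let $u$ be a continuity point and $\zeta>0$. Choose $u<u'<u''$ with $b(u'')<b(u)+\zeta/2$. Lemma \ref{ghost} on $[h_{u'},h_{u''}]$, with $t=n^{-\zeta/3}$, shows that
\begin{equation}\label{max}
P_{h_{u'}}\big(|\C_{r_{u'}}(0)|\ge n^{b(u)+\zeta}\big)\text{ is negligible}.
\end{equation}
As $\zeta$ is arbitrary, it follows that
\begin{equation}\label{typ}
P_{h_u}\big(|\C_{r_u}(0)|\ge\chi_u/2\big)=n^{-o(1)}.
\end{equation}

\begin{lem}\label{fat}
Let $u$ be a continuity point, $0<\zeta<1$, and $A=\{z:\tau_u(z)\ge n^{-\zeta}\}$. Then $|A|\ge n^{b(u)-\zeta}$ for large $n$.
\end{lem}

\begin{proof}
Suppose this fails along a subsequence. Choose a continuity point $u_0<u$ with $b(u_0)>b(u)-\zeta/4$, and $u_1\in(u_0,u)$. Put
\[r=r_{u_0},\quad D=B_{3r},\quad V=\chi_{u_0}/2,\quad w=n^{\min\{\zeta/(10d),\,\lambda/(2d)\}},\quad A'=A+B_{3w}.\]
Then $|A'|\le Vn^{-\zeta/2}$.

Call a cluster of $D$ \emph{large} if it has at least $V$ sites. Call $x\in B_r$ \emph{crowded} if at least $\frac43\theta|B_w|$ sites of $x+B_w$ lie in large clusters. If $x$ is crowded, put $F_x=D$. Otherwise at most one large cluster contains $\frac23\theta|B_w|$ or more sites of $x+B_w$. Let $F_x$ be that cluster, or $\emptyset$ if there is none. Then $F_x$ is increasing in $X$.

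We claim that, uniformly in $x$ and in $h\in[h_{u_1},h_u]$,
\begin{equation}\label{crowd}
P_h(x\text{ is crowded})=o(1),\qquad P_h(F_x=\emptyset)=o(1).
\end{equation}
The first statement follows from the ergodic theorem, since $P_{h_+}(|\C|\ge K)<\frac43\theta$ for some fixed $K$. For the second, let $N=n^{1/(2d)}$, and choose a parameter in the upper half of $[h_{u_0},h_{u_1}]$ at which $\Two(w,N)$ has probability $o(1)$. With probability $1-o(1)$, the box $x+B_w$ then meets a large cluster, by \eqref{typ} and Lemma \ref{boost}. It also has at least $\frac23\theta|B_w|$ sites in infinite clusters, by the ergodic theorem. All these clusters reach $x+\partial B_N$, so they are joined in $D$. Monotonicity gives \eqref{crowd}.

Compute $F_x$ by exploring the clusters of $D$ that meet $x+B_w$. Since $6r\le r_u$, a site outside $x+A+B_{2w}$ is evaluated with probability at most $Cw^dn^{-\zeta}$. This has two consequences. First, for an independent copy $F_x'$,
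\[E\,\dd(F_x,F'_x)\ge1-P(F_x=\emptyset)-P(x\text{ is crowded})-|A'|/V-Cw^dn^{-\zeta}\ge\tfrac12 .\]
Second, by \eqref{load}, if $\pi(j)\notin x+A'$ then $\delta_j\le Cw^{2d}n^{-\zeta}+Cw^{-\gamma}\le n^{-\kappa}$ for some $\kappa>0$.

For the other indices let $\Phi=\sum_{y\in D}H(|\C_D(y)|)$. We have
\[\dd\big(F_x(X^{j,0}),F_x(X^{j,k})\big)\le\nabla_j1_{F_x\ne\emptyset}+\nabla_j1_{x\text{ crowded}}+\nabla_j\Phi/V .\]
Indeed, suppose the first two terms vanish and the left side does not. Then the two sets are large clusters $K\subset K'$, and $\nabla_j\Phi\ge|K|\,\dd(K,K')$.

Each $j$ satisfies $\pi(j)\in x+A'$ for at most $|A'|$ sites $x$. Summing \eqref{os2} over $x\in B_r$ therefore gives
\[\frac{|B_r|}2\le\sum_x\Big(n^{-\kappa}\TI(H(|F_x|))+\TI(F_x\ne\emptyset)+\TI(x\text{ crowded})\Big)+\frac{|A'|}V\TI(\Phi).\]
Integrate over $[h_{u_1},h_u]$. Since $H(|F_x|)\le C\log n$ and $\Phi\le C|B_r|\log n$, \eqref{russo} and \eqref{crowd} show that the right side integrates to $o(|B_r|)$. This is a contradiction.
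\end{proof}

The next proof averages over shells, as in \cite{DRT}.

\begin{lem}\label{far}
Let $u$ be a continuity point, and let $u'>u$ satisfy $d(1+u')<(d+\gamma)(1+u)$. Then
\[\sum_{\|z\|\ge r_{u'}/4}\tau_{u'}(z)\ge n^{b(u)+u'-u-o(1)}.\]
\end{lem}

\begin{proof}
Let $w=r_u$, $S=\lceil\log n\rceil^2$ and $\eta=(\log n)^{-2/a}$. Fix an integer $t\in[r_{u'}/4,r_{u'}/2]$. Put $D=B_{t+5wS}$ and $F=\C_D(0)\cap\partial D$, so that $P(F\ne\emptyset)\ge\theta$. By the choice of $u'$, there is $\kappa>0$ such that $P(\max_DR_v>w)\le n^{-2\kappa}$.

By \eqref{russo} there is $h\in[h_u,h_{u'}]$ with $\TI(H(|F|))\le C\log n$. We work at this $h$. Choose $s\in\{t+5wi:0\le i<S\}$ such that the indices with $s<\|\pi(j)\|\le s+5w$ contribute at most $C/\log n$ to this total influence. Let $\F$ be generated by the variables located in $B_s$. Let $\Omega\in\F$ be the event that
\[P(\max_DR_v>w\mid\F)\le n^{-\kappa},\qquad P(v\in\C_D(0)\mid\F)\le\eta\ \text{ whenever }\|v\|>s+3w.\]

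Apply \eqref{os2} conditionally on $\F$ to the exploration of $\C_D(0)$. On $\Omega$, its left side is at least $(1-\eta)P(F\ne\emptyset\mid\F)$. Now let $\|\pi(j)\|>s+5w$. For $v$ within distance $w$ of $\pi(j)$, the event $\{R_v\ge\|v-\pi(j)\|\}$ is independent of $\F$. On $\Omega$, such a $v$ is evaluated with conditional probability at most $2d\eta$. Any other site of $D$ needs $j$ only if its coding radius exceeds $w$. So on $\Omega$ the conditional probability of reading $j$ is at most $C\eta^a+n^{-\kappa}\le C(\log n)^{-2}$. Taking expectations,
\[(1-\eta)P(\Omega,\ F\ne\emptyset)\le C/\log n .\]
Hence, with probability at least $\theta/2$, there is an $\F$-measurable site $v$ with $\|v\|>s+3w$ and $P(v\in\C_D(0)\mid\F)>\eta$.

For any site $v$ with $\|v\|>s+3w$, the increasing event $\{|\C_w(v)|\ge\chi_u/2\}$ has conditional probability at least $n^{-o(1)}$. Indeed, its intersection with $\{\max_{v+B_w}R\le w\}$ is independent of $\F$, and has probability at least $n^{-o(1)}-Cw^{-\gamma}$ by \eqref{typ}. Apply Harris' inequality given $\F$. It shows that, with probability at least $n^{-o(1)}$, the cluster $\C_{r_{u'}}(0)$ has at least $\chi_u/2$ sites with norm in $(t,t+6wS]$. Summing over $n^{u'-u-o(1)}$ disjoint ranges of this form proves the lemma.
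\end{proof}

\begin{prop}\label{point}
Along some sequence $r\to\infty$ there are sites $x_0=x_0(r)$ with $r/4\le\|x_0\|\le r$ and $P_{h_{1/2}}(x_0\in\C_r(0))=r^{-o(1)}$.
\end{prop}

\begin{proof}
Fix a continuity point $u<1/2$ and put $r=r_u$. Applying Lemma \ref{far} to continuity points that increase to $u$, we get
\begin{equation}\label{farmass}
\sum_{\|z\|\ge r/4}\tau_u(z)\ge n^{b(u)-o(1)}.
\end{equation}
Let $u'>u$ be a continuity point close to $u$, and $\Delta=b(u')-b(u)$. Then $\Delta>0$ by Lemma \ref{far}, and $\Delta\to0$ as $u'\downarrow u$. So it suffices to find, for large $n$, a site $x_0$ for which the probability is at least $n^{-2\Delta}$. Suppose that along a subsequence there is none.

Put $\zeta=\Delta/10$, $V=n^{b(u)+\zeta}$, $T=n^{2b(u)+5\zeta}$ and $A=\{z:\tau_{u'}(z)\ge n^{-\zeta}\}$. By Lemma \ref{fat} and Markov's inequality, $n^{b(u')-\zeta}\le|A|\le n^{b(u')+2\zeta}$. For $z\in\Z^d$ define
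\[N_y(z)=\big|\{y'\in(z-A)\cap\C_r(y):\|y'-y\|\ge r/4\}\big|,\qquad N(z)=\sum_{y\in A}N_y(z).\]

We claim that $P_{h_u}(N(z)>T)$ is negligible, uniformly in $z$. Choose $u''\in(u,1/2)$ such that $P_{h_{u''}}(|\C_{2r}(0)|\ge V)$ is negligible, using \eqref{max}. Let $g_y=\min\{1,N_y(z)/V\}$, computed by exploring $\C_r(y)$. The number of $y$ whose exploration evaluates a site $v$ is at most $1+\sum_{v'\sim v}|\C_{2r}(v')|$. So $\sum_y\delta_j(y)\le CV$ on $[h_u,h_{u''}]$, by \eqref{load}. Our supposition gives $E_{h_{u''}}N(z)\le|A|^2n^{-2\Delta}\le T/2$. By Lemma \ref{dev},
\[P_{h_u}\Big(\sum_yg_y\ge T/V\Big)\le\exp(-cT/V^2)=\exp(-cn^{3\zeta}).\]
Since $N(z)=V\sum_yg_y$ except with negligible probability, the claim follows.

Couple all parameters monotonically by i.i.d.\ uniform variables. Let $N^*(z)$ count those pairs $(y,y')$ in $N(z)$, at parameter $h_u$, for which also $y\in\C_{r_{u'}}(0)$ and $z\in\C_{r_{u'}}(y')$ at parameter $h_{u'}$. Harris' inequality gives $EN^*(z)\ge n^{-2\zeta}EN(z)$. If $N^*(z)>0$, then $z\in\C_{3r_{u'}}(0)$ at parameter $h_{u'}$. By the claim and \eqref{farmass},
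\[E_{h_{u'}}|\C_{3r_{u'}}(0)|\ge\frac1T\sum_zEN^*(z)-o(1)\ge\frac{n^{-2\zeta}|A|^2n^{b(u)-o(1)}}T\ge n^{b(u')+\zeta-o(1)}.\]
This contradicts the continuity of $b$ at $u'$.
\end{proof}

\subsection{From one direction to all directions}\label{slad}

\begin{prop}\label{blocks}
For each $\delta>0$ there are $h'\in J$, a scale $\ell$, and a notion of \emph{good} $x\in\Z^d$ with the following properties.
\begin{itemize}
\item Goodness of $x$ depends only on variables located in $\ell x+B_{5\ell}$, and has $P_{h'}$-probability at least $1-\delta$.
\item Each good $x$ has a nonempty connected open set $K_x\subset\ell x+B_{4\ell}$, and $K_x\cap K_{x'}\ne\emptyset$ for good neighbours $x,x'$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: links.} Take $r$ and $x_0$ from Proposition \ref{point}. For $t\in(0,1)$ write $P^t$ for the law at parameter $h_{(1+t)/2}$, and put
\[N=r^{\lambda/2},\qquad w_t=tN^\lambda,\qquad\rho_t=re^{t\sqrt{\log r}}.\]
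Let $L_t(z)=\{B_{w_t}\lra z+B_{w_t}\text{ in }B_{\rho_t}\}$. We call $L_t(z)+y$ a \emph{$t$-link} between the \emph{nodes} $y$ and $y+z$. By Lemma \ref{boost}, for $t<t'$ there is $\kappa>0$ such that, for large $r$ and all $z$,
\begin{equation}\label{star}
P^t(L_t(z))\ge r^{-\kappa}\quad\Longrightarrow\quad P^{t'}(L_{t'}(z))\ge1-r^{-\kappa}.
\end{equation}

Let $\G_t=\{z:P^t(L_t(z))\ge1/2\}\subset B_{2\rho_t}$. For large $r$ it contains $x_0$, by \eqref{star}. It also contains $B_{r^\lambda/2}$, by Lemma \ref{zone} at scale $r$, because $B_{w_t}\lra\infty$ with probability $1-o(1)$.

Let $\Det_t$ be the largest absolute determinant of $d$ vectors in $\G_t$. Along a subsequence, $\log\Det_t/\log r\to\omega(t)\le d$ for all $t$, with $\omega$ nondecreasing. Fix a continuity point $t$ of $\omega$. Let $x_1,\dots,x_d\in\G_t$ attain $\Det_t$, and let $\varphi_1,\dots,\varphi_d$ be the dual basis. Replacing $x_l$ by $z$ shows that
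\begin{equation}\label{dual}
|\varphi_l(z)|\le\Det_{t'}/\Det_t\qquad(z\in\G_{t'},\ t'\ge t).
\end{equation}
In particular $|\varphi_l|\le1$ on $B_{r^\lambda/2}$, so $\|x_l\|\ge r^\lambda/3\gg N$. Therefore links in the directions $x_0,\dots,x_d$ that share a node $y$ are joined in $y+B_N$, unless $\Two(N^\lambda,N)+y$ occurs. If it does not occur we call $y$ \emph{glued}. Each fixed subinterval of $J$ contains a parameter at which a node is glued except with probability $O(r^{-\lambda^2/2})$.

\smallskip
\emph{Step 2: $\omega(t)=d$.} Suppose not. Fix $0<\nu<\min\{1-\omega(t)/d,\lambda^2/2\}$ and put $m=r^\nu$. Choose $t<t_1<\dots<t_5$ in the following order. First take $t_5$ with $\omega(t_5)<\omega(t)+\nu/2$. Then take $t_4$, and let $\kappa\le\nu$ satisfy \eqref{star} for $(t,t_4)$. Then take $t_3$ with $\omega(t_3)<\omega(t)+\kappa/8$, and finally $t_1,t_2$.

By Hadamard's inequality some $\varphi_l$ has norm at least $c\,\Det_t^{-1/d}$. So, after relabelling, there is $y\in\R^d$ with $\|y\|\le r$ and $\varphi_1(y)=m=\max_l|\varphi_l(y)|$. Choose a path $y_0=0,y_1,\dots,y_p$ with steps $\pm x_l$, $1\le l\le d$, and $p\le d(m+1)$, such that $\varphi_l(y_i)=\varphi_l(iy/p)+O(1)$ for all $i,l$. Then $\|y_i\|\le C\rho_t$.

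We build a ladder on the nodes $y_i+sx_0$, $0\le s\le Q$, where
\[Q_0=\lceil(\rho_{t_4}/r)\log r\rceil,\qquad Q=Q_0\lceil\log r\rceil=r^{o(1)}.\]
Split $\{0,\dots,p\}$ into consecutive \emph{windows} with between $W$ and $2W$ elements, where $W=\lceil r^{\kappa/4}\rceil$.

\emph{Lines.} The line at $i$ is the event that the $t_1$-links between $y_i+sx_0$ and $y_i+(s+1)x_0$ occur for all $0\le s<Q$. By \eqref{star} it has $P^{t_1}$-probability $1-o(1)$. Compute it by exploring, for each link, the clusters of its starting box inside its domain.

Consider a parameter between those of $P^{t_1}$ and $P^{t_2}$. By \eqref{star} for $(t_2,t_3)$, the exploration from a node $y'$ evaluates a given site $v\notin y'+\G_{t_3}$ with probability at most $r^{-\kappa'}$, for some $\kappa'>0$. By \eqref{dual}, $|\varphi_1|\le r^{\kappa/8}$ on $\G_{t_3}$ and $|\varphi_1(x_0)|\le1$. So, for fixed $v$, all but $Cr^{\kappa/8}$ of the lines evaluate $v$ with probability at most $Qr^{-\kappa'}$. A line chosen uniformly from a window thus evaluates $v$ with probability at most $r^{-c}$.

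By \eqref{load}, Lemma \ref{dev} applies to the number of lines in a window, with $\Lambda=CWr^{-ac}$. So a window contains no line with $P^{t_2}$-probability at most $\exp(-r^{c'})$.

\emph{Rungs.} Fix two consecutive windows and $s\in\{0,Q_0,2Q_0,\dots,Q\}$. The rung at $s$ is the event that the $t_4$-links between successive nodes $y_i+sx_0$ occur throughout the two windows. It involves only spins in $sx_0+B_{C\rho_{t_4}}$. Require in addition that these spins have coding radius at most $\rho_{t_4}$. The resulting events are independent for different $s$, because $Q_0\|x_0\|\gg\rho_{t_4}$. Under $P^{t_4}$ each fails with probability at most $4Wr^{-\kappa}+Cr^{-\gamma}$. Hence all rungs fail with probability at most $r^{-c\log r}$.

There are $r^{\nu+o(1)}$ nodes. So at a suitable parameter between those of $P^{t_4}$ and $P^{t_5}$, the following all hold with probability $1-o(1)$: every node is glued, every window has a line, every two consecutive windows have a rung, and the lines at $0$ and $p$ occur. Then all these lines are connected within a box of radius $O(Qr)\le\rho_{t_5}$. Hence $y_p\in\G_{t_5}$. But $\varphi_1(y_p)\ge m-C$, whereas \eqref{dual} gives $|\varphi_1(y_p)|\le r^{\nu/2}$. This contradiction proves $\omega(t)=d$.

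\smallskip
\emph{Step 3: blocks.} Fix $t'>t$ and the corresponding $\kappa$ in \eqref{star}. Let $\ell=\lfloor r^{1+\nu'}\rfloor$ with $0<d\nu'<\min\{\kappa,\lambda^2/2\}$. The nodes are now the points of the lattice generated by $x_1,\dots,x_d$. By Step 2, a box of radius $3\ell$ contains at most $r^{d\nu'+o(1)}$ of them.

Call $x$ good if every node in $\ell x+B_{3\ell}$ is glued and has its $t'$-links in the directions $x_1,\dots,x_d$, and if $R_v\le\ell$ on $\ell x+B_{4\ell}$. At a suitable parameter $h'\in J$ this has probability $1-o(1)$. Since $\rho_{t'}=o(\ell)$, the links at the nodes of $\ell x+B_{2\ell}$ then lie in one cluster $K_x$ of $\ell x+B_{4\ell}$. Neighbouring blocks share such a node.
\end{proof}

\subsection{Improving the coding tail}\label{sB}

Being undecided at a large radius is a rare event, so it rarely survives a small noise. This lets us trade a small change of $h$ for a better tail.

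\begin{lem}\label{sand}
Assume the hypothesis of Theorem \ref{opt}(a), which (B) implies. Let $h_1<h_2$. There is a system $\tilde\si$, on an open interval of parameters, that satisfies (i)--(iv) and (A) and has the following property. Its variables come in finite groups $Y_j$, $j\in I$, and a.s.
\[\si(X^-)\le\tilde\si\le\si(X^+),\]
where $X_j^\pm$ are functions of $Y_j$ whose laws lie stochastically between $\mu^{(h_1)}$ and $\mu^{(h_2)}$.
\end{lem}

\begin{proof}
Take an open interval whose closure lies in $(h_1,h_2)$. Let $Y_j$ consist of $X_j$ and two sets of $M$ further independent variables, all with law $\mu^{(h)}$. Put $X_j^-=0$ if the first set is all $0$, and $X_j^-=X_j$ otherwise. Put $X_j^+=k$ if the second set is all $k$, and $X_j^+=X_j$ otherwise. For large $M$ the laws are as required.

Let $T_v^\pm$ be the least $m$ such that the values of $X^\pm$ on $I_v(m)$ force the spin $\pm1$ at $v$, with $T_v^\pm=\infty$ if there is none. Then $\min\{T_v^+,T_v^-\}\le R_v(X)<\infty$. Set $\tilde\si_v=+1$ if $T_v^+\le T_v^-$, and $\tilde\si_v=-1$ otherwise. This is increasing and equivariant, lies between $\si(X^-)$ and $\si(X^+)$, and has coding radius at most $\min\{T_v^+,T_v^-\}$.

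Obtain $Z$ from $X$ by resampling $X_j$ whenever both special events occur at $j$. Then $X^-\le Z\le X^+$, and $Z$ is a standard noisy copy of $X$. If $\min\{T_v^+,T_v^-\}>m$, then both $X$ and $Z$ belong to $U=\{R_v>m\}$. Hypercontractivity on finite product spaces \cite[Chapter 10]{OD} gives $P(X\in U,Z\in U)\le P_h(U)^{1+c}$, where $c>0$ depends only on $\mu^{(h)}$ and $M$. Since $P_h(U)\le m^{-d+o(1)}$, this proves (A).
\end{proof}

For $h<h_c$, take $h<h_1<h_2<h_c$. Then $\tilde\si$ dominates $\si$ at $h$ and does not percolate. So Section \ref{ssub} gives part (b) under (B), and also under the hypothesis of Theorem \ref{opt}(a).

Now let $h>h_c$, and take $h_c<h_1<h_2<h$. Apply Proposition \ref{blocks} to $\si$ in case (A), and to $\tilde\si$ in case (B), inside $(h_1,h_2)$. In both cases the sets $K_x$ are functions of i.i.d.\ variables $Y_j$. They are open in $\si(X^+)$, where $X_j^+$ is a function of $Y_j$ with law dominated by $\mu^{(h_2)}$.

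For small $\delta_0>0$, the law $\mu^{(h)}$ is a mixture of the point mass at $k$, with weight $\delta_0$, and a law that dominates $\mu^{(h_2)}$. So we can couple $X\sim P_h$ with $Y$, independently over $j$, such that
\begin{equation}\label{couple}
X_j\ge X_j^+,\qquad P(X_j=k\mid Y_j)\ge\delta_0 .
\end{equation}
In particular the sets $K_x$ are open in $\si(X)$.

\subsection{Local uniqueness}

Fix $h>h_c$ and the coupling \eqref{couple}, with $\delta$ in Proposition \ref{blocks} small. From now on the only tail assumption we use is $\sup_vP_h(R_v>m)=o(m^{-d})$. Let $M\to\infty$ and $D=B_{5M}$.

Let $\mathcal S$ be the set of good $x$ with $\ell x\in B_{4M}$ that lie in the infinite component of the complement of every bad $*$-cluster. Put $\mathcal B=\bigcup_{x\in\mathcal S}K_x$. Both sets are functions of $Y$. With probability $1-o(1)$, all bad $*$-clusters near $D$ have diameter $O(\log M)$. Two points of $\mathcal S$ can then be joined by following a direct path and making detours along the connected boundaries of these clusters. So $\mathcal B$ lies in one open cluster of $D$.

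Choose $m_0$ with $P_h(R_v\le m_0,\si_v=+1)>0$ for all $v$. By monotonicity, $X\equiv k$ on $I_v(m_0)$ forces $v$ to be open. Let $\Gamma_x$ be the union of the sets $I_v(m_0)$ over $v\in\ell x+B_{4\ell}$. Its size is bounded. Let $L\ge10\ell+m_0$ be a large constant. Call the cube $\ell x+[0,\ell)^d$ \emph{free} if $x\in\mathcal S$ and no $v\in D$ with $\|v-\ell x\|>3L$ needs an index of $\Gamma_x$.

\begin{lem}\label{free}
There is $c>0$ such that, with probability $1-o(1)$, every path of diameter at least $M/4$ in $B_{3M}$ meets at least $M^c$ free cubes.
\end{lem}

\begin{proof}
We use a multiscale argument of the type in \cite{Go}. Place a ball $v+B_{2R_v}$ at each $v\in D$ with $R_v>L$. Place a ball $\ell x+B_{\ell(e+2)}$ at each bad $x$, where $e$ is the diameter of its bad $*$-cluster. A site of $B_{3M}$ outside all balls lies in a free cube.

Let $s_i=10\ell\cdot100^i$ and $s_{-1}=0$. A ball has \emph{level} $i$ if its radius is in $(s_{i-1},s_i]$. Call a site $z$ \emph{$i$-bad} if $z+B_{s_i}$ contains the centre of a ball of level $i$, or, for $i\ge1$, two $(i-1)$-bad sites more than $20s_{i-1}$ apart. This depends only on pairs $(X_j,Y_j)$ located in $z+B_{3s_i}$.

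Let $p_i$ be the supremum over $z$ of the probability that $z+B_{s_i}$ contains an $i$-bad site. Let $\ep_i$ be the supremum of the probability that $z+B_{2s_i}$ contains the centre of a ball of level $i$. By independence, $p_0\le\ep_0$ and $p_i\le\ep_i+Cp_{i-1}^2$, where $C$ depends only on $d$. The Peierls estimate and the tail assumption show two things, uniformly in $M$: $\ep_i\to0$, and $\sup_i\ep_i$ is as small as we like if first $\delta$ is small and then $L$ is large. Hence $p_i\to0$.

Take $i$ with $s_i\le M/4<s_{i+1}$. With probability $1-o(1)$, no site of $D$ is $i$-bad and no ball of higher level meets $D$. A path of diameter at least $s_i$ without $i$-bad sites contains two disjoint subpaths of diameter at least $s_{i-1}$ without $(i-1)$-bad sites. Indeed, it crosses from one of its sites $z$ to $z+\partial B_{s_i}$, and the $(i-1)$-bad sites in $z+B_{s_i}$ have diameter at most $20s_{i-1}$. Iterating, we find $2^i$ sites of the path that are not bad at any level up to $i$. They lie outside all balls.
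\end{proof}

\begin{lem}\label{touch}
Uniformly in $M$ and $o\in D$, the probability that $\C_D(o)$ avoids $\mathcal B$ and meets at least $m$ free cubes is at most $Ce^{-cm}$.
\end{lem}

\begin{proof}
Condition on $Y$. For $W\subset\mathcal S$ with $|W|=q$, let $A_W$ be the following event: $\C_D(o)$ avoids $\mathcal B$, the cubes indexed by $W$ are free and meet $\C_D(o)$, and all coding radii in $D$ are finite. Let $A_W'$ be the image of $A_W$ under the map that sets $X_j=k$ on $\bigcup_{x\in W}\Gamma_x$. By \eqref{couple}, $P(A_W\mid Y)\le C^qP(A'_W\mid Y)$.

We show that a configuration $\xi$ belongs to at most $C^q$ of the sets $A'_W$. Let $G$ be the graph of sites of $D$ that are open in $\xi$. Let $T$ be the union of those boxes $\ell x+B_{4\ell}$, $x\in\mathcal S$, that are entirely open in $\xi$.

Suppose $\xi$ is the image of $\xi_0\in A_W$, and let $S$ be the set of sites of $G$ that are closed in $\xi_0$. Because the cubes are free, $S\subset\bigcup_{x\in W}(\ell x+B_{3L})$. The component of $o$ in $G-S$ is the cluster $\C_D(o)$ of $\xi_0$, which avoids $\mathcal B$. Each box of $T$ contains a set $K_x$, so every such box that this component meets must also meet $S$. Hence $|S|+|T(S)|\le Cq$. Moreover $T(S)$ meets every cube indexed by $W$. By Lemma \ref{sep} there are at most $8^{Cq}$ possibilities for $T(S)$, and each allows at most $2^{Cq}$ sets $W$.

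It follows that $\sum_WP(A_W\mid Y)\le C_1^q$ for a constant $C_1$. On the event in the lemma, at least $\binom mq$ of the events $A_W$ occur. Its probability is thus at most $(C_1q/m)^q$. Take $q=\lfloor m/(2C_1)\rfloor$.
\end{proof}

Combine the two lemmas and sum over $o\in B_{3M}$. With probability $1-o(1)$, every open path of diameter at least $M/4$ in $B_{3M}$ is connected in $D$ to $\mathcal B$, and $\mathcal B$ lies in one cluster of $D$. By ergodicity, a box of radius $M/10$ at the centre of $[0,M)^d$ is connected to infinity with probability $1-o(1)$. Hence $P_h(U_M)\to1$.

\subsection{Completion of the proof}

What remains is static renormalization, as in \cite{Pi}. Call $x$ \emph{$M$-good} if $U_M+Mx$ occurs and $R_v\le M$ on $Mx+B_{5M}$. This field has a fixed range of dependence, and its density is close to $1$ for large $M$. The long open paths in the cubes $Mx+[0,M)^d$ of two $M$-good neighbours are connected. The Peierls estimate in $\Z^2\times\{0\}^{d-2}$ therefore gives percolation in a slab.

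Suppose $\C$ is finite with diameter at least $M$, and let $A$ be the set of $x$ whose cubes it meets. No $x$ in the outer boundary of $A$ is $M$-good, since otherwise $\C$ would be connected to the long path in the cube of $x$. This boundary is $*$-connected, surrounds $0$, and has at least $\max\{\diam A,c|A|^{(d-1)/d}\}$ sites. The Peierls estimate gives both bounds in (a1), after adjusting $c$ for small $n$.

Suppose $B_n\not\lra\infty$. Let $A$ be the set $\{x:Mx\in B_{n-3M}\}$ together with all $M$-good clusters that meet or neighbour it. Then $A$ is finite and its outer boundary has no $M$-good site. This gives the bound $e^{-cn^{d-1}}$.

Finally let $d=2$. With probability tending to $1$ as $M\to\infty$, all $x$ with $\|x\|=20$ are $M$-good. Their paths then form an open circuit that separates $B_{10M}$ from $\partial B_{30M}$. Lemma \ref{fsc} gives the exponential tail of $|\C^{-*}|$. This completes the proof of Theorem \ref{main}.\qed

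\section{Proof of Theorem \ref{opt}}

\emph{Part (a).} Statement (b) was proved in Section \ref{sB}. For (a2), take $h_c<h_1<h_2<h$ in Lemma \ref{sand}. The system $\tilde\si$ percolates at all its parameters, so it satisfies (a2) by Theorem \ref{main}. It is dominated by $\si$ at $h$, and the statements in (a2) are monotone.

\medskip\noindent
\emph{Part (b): the construction.} Take $k=1$ and $p=\mu^{(h)}(1)=e^h/(1+e^h)$. Fix $\ep>0$ small, then $\delta>0$ much smaller, then $L_0$ large. For $i\ge1$ put
\[L_i=\lceil L_{i-1}^{1+\ep}\rceil,\qquad w_i=1000L_{i-1},\qquad m_i=\lceil(d-\delta)\log_2L_i\rceil.\]
For each level $i$, each site has two private groups of $m_i$ bits. The site is a \emph{plus marker} of level $i$ if the first group is all $1$, and a \emph{minus marker} if the second is all $0$. Two distinct markers of the same sign and level $i$ are \emph{partners} if they are within distance $L_i$.

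A \emph{corridor} of level $i$ is the $w_i$-neighbourhood of the segment between two plus partners. A \emph{wall} of level $i$ is a set $\{v:|\,\|v-y\|-2L_i|\le w_i\}$, where $y$ is a minus marker that has a partner.

To find $\si_v$, go through the levels $i=1,2,\dots$. If $v$ is in no wall of level $i$, stop with $+1$. Otherwise, if $v$ is in no corridor of level $i$, stop with $-1$. Otherwise continue. If the procedure never stops, put $\si_v=+1$. This rule is increasing and equivariant, and level $i$ uses only bits within distance $4L_i$.

A site lies in a wall and in a corridor of level $i$ with probability at most
\[CL_i^{2d-1}w_i(1-p)^{2m_i}\cdot L_i^{d+1}w_i^{d-1}p^{2m_i}\le C(L_{i-1}/L_i)^dL_i^{4\delta},\]
because $p(1-p)\le1/4$. The levels are independent. So, uniformly in $p$, a site is undecided after level $i$ with probability at most $L_i^{-d+4\delta(1+\ep)/\ep+o(1)}$. For small $\ep$ and $\delta$ this gives $\sup_hP_h(R_0>m)=O(m^{-s})$.

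\medskip\noindent
\emph{Good sites.} Now restrict $p$ to an interval around $1/2$ on which both marker probabilities lie in $[L_i^{-d+\delta/2},L_i^{-d+2\delta}]$ for all $i$. All sites are $0$-good. Call $x$ \emph{$i$-good} if two conditions hold. First, each box of radius $L_i/10$ in $x+B_{5L_i}$ contains level-$i$ markers of both signs. Second, the sites of $x+B_{5L_i}$ that are not $(i-1)$-good have diameter at most $20L_{i-1}$.

This depends only on bits within distance $6L_i$. So the probability $p_i$ that some site of $B_{L_i}$ is not $i$-good satisfies
\[p_i\le\exp(-L_i^{\delta/3})+C(L_i/L_{i-1})^{2d}p_{i-1}^2 .\]
By induction $p_i\le1/L_i$.

\medskip\noindent
\emph{Disconnection.} Let $\si^i$ be the configuration in which all sites undecided after level $i$ are closed. Inside walls of level $i$ we have $\si^i=\si^{i-1}$. We claim that, if $x$ is $i$-good, no $\si^i$-open path joins $x+B_{L_i}$ to $x+\partial B_{3L_i}$. For $i=0$ this is trivial. For $i\ge1$ such a path would cross a wall centred within distance $L_i/10$ of $x$. It would then pass through an $(i-1)$-good site at depth at least $4L_{i-1}$ in that wall, contradicting the claim for $i-1$.

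With probability at least $L_{i+1}^{-2d}$, two specified minus markers create a wall of level $i+1$ that contains $B_{3L_i}$. Independently, with probability $1-o(1)$, the origin is $i$-good and no corridor of level $i+1$ meets this box. Then $\si=\si^i$ there. So $P_h(B_{L_i}\not\lra\infty)\ge\frac12L_{i+1}^{-2d}$ for large $i$.

\medskip\noindent
\emph{Connection.} Consider a path of $i$-good sites with diameter at least $5L_i$. Choose a plus marker within distance $L_i/10$ of each of its sites. Successive markers are equal or partners. Follow the segments between them by a lattice path.

The nearby sites that are not $(i-1)$-good form groups of diameter at most $20L_{i-1}$, at distance more than $L_i$ from each other. Go around each group along the boundary of a box of radius $21L_{i-1}$, and discard an initial or final piece lying inside such a box. We obtain a path of $(i-1)$-good sites that stays within distance $L_i$ of the original path and within distance $w_i/2$ of the segments. Its diameter is smaller by at most $L_i$.

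Start from a straight path of length $5L_i$ at the origin, whose sites are all $i$-good with probability $1-o(1)$, and iterate down to level $0$. This gives a path of diameter at least $L_i$ in $B_{10L_i}$ whose sites lie in corridors of every level $1,\dots,i$. None of them stops with $-1$ by level $i$.

A wall of level $i+1$ meets $B_{10L_i}$ with probability at most $CL_{i+1}^{4\delta}L_i/L_{i+1}=o(1)$. If none does, the path is open. Hence $P_h(|\C|\ge L_i)\ge cL_i^{-d}$ for large $i$.\qed

\end{document}
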